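\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{hyp}{Hypothesis}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TV}[1]{\left\lVert#1\right\rVert_{\mathrm{TV}}}

\title[Cutoff for the Navier--Stokes equations with small degenerate noise]{The cutoff phenomenon in total variation for the 2D Navier--Stokes equations with small degenerate stable noise}
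\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the two-dimensional Navier--Stokes equations on the torus with viscosity $\nu$, driven by Brownian or $\alpha$-stable noise of small amplitude $\e$ on finitely many Fourier modes, possibly only four. Under the bracket condition of Hairer and Mattingly, and for all $\alpha\in(0,2]$, every nonzero initial vorticity exhibits a cutoff in total variation with a window of order one.

The cutoff time is in general not the one predicted by linearization. In equilibrium the mode $k$ has size $\e^{n(k)}$, where $n(k)$ counts the forced modes needed to generate $k$. For an open dense set of initial values the cutoff occurs at time $\frac{\gamma}{\nu}\ln(1/\e)$, where $\gamma=\max_k n(k)/|k|^2$. The standard four-mode forcing has $\gamma=5/2$. When the maximizing modes have a common length, we identify the cutoff profile in terms of an infinite triangular system. The proofs rest on a smoothing estimate in total variation which is uniform over all the scales $\e^{n(k)}$. It is derived from a three-balls inequality on path space.
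\end{abstract}

\maketitle

\section{\textbf{Exposition}}

\subsection{\textbf{Introduction}}\hfill

A family of ergodic Markov processes has a \emph{cutoff} if its distance to equilibrium stays almost maximal up to a diverging time and then drops to zero within a much shorter period. The notion originates in card shuffling \cite{AD}. For a stable equilibrium perturbed by noise of amplitude $\e\to0$, cutoff in total variation was proved by Barrera and Jara \cite{BJ} for Brownian noise, and by Barrera and Pardo \cite{BP} for linear systems with L\'evy noise. Barrera, H\"ogele and Pardo \cite{BHP} treated nonlinear coercive systems with layered stable noise of index $\alpha>3/2$. Lee, Ramil and Seo \cite{LRS} treated the underdamped Langevin equation.

These results are finite-dimensional, and they share one mechanism. The equilibrium is close to that of the linearized system, and the cutoff occurs when the deterministic orbit comes within distance $\e$ of the fixed point. The same time scale governs the Wasserstein results for nonlinear systems \cite{BHP2} and for the linear heat and wave equations \cite{BHP3}. We know of no small noise cutoff theorem in total variation for a nonlinear stochastic PDE.

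This article proves one for the vorticity equation
\begin{equation}\label{NS}
\ud X_t=\big(\nu\Delta X_t+B(X_t,X_t)\big)\ud t+\e\,\ud L_t,\qquad X_0=x,
\end{equation}
on $\mathbb{T}^2=(\RR/2\pi\ZZ)^2$, where $L$ acts on finitely many Fourier modes. Unique ergodicity of \eqref{NS} is due to Hairer and Mattingly \cite{HM} for Brownian noise, following \cite{EM,MP}. Peng, Zhai and Zhang \cite{PZZ} proved it for a class of subordinated Brownian motions with light tails. There are three obstacles to a cutoff theorem.
\begin{enumerate}
\item[(a)] The linearization at $0$ cannot serve for comparison, since its unforced modes are deterministic. All randomness in these modes comes from the nonlinearity.
\item[(b)] The equilibrium has infinitely many scales $\e,\e^2,\e^3,\dots$, and total variation detects a discrepancy at any of them.
\item[(c)] The regularity and mixing estimates in \cite{HM,HM2,PZZ} concern weak distances and fixed $\e$. We need total variation, with the correct power of $\e$ in every mode.
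\end{enumerate}

The answer has a simple description. The mode $k$ is produced by nonlinear interactions of at least $n(k)$ forced modes, so its equilibrium size is $\e^{n(k)}$. Its initial value decays like $e^{-\nu|k|^2t}$ and remains visible until time $n(k)\ln(1/\e)/(\nu|k|^2)$. Generically, the cutoff occurs at the largest of these times. For the forcing $\{\pm(1,0),\pm(1,1)\}$ this is
\[
\frac{5}{2\nu}\ln(1/\e),
\]
although the deterministic orbit is of order $\e$ already at time $\nu^{-1}\ln(1/\e)$. The last mode to forget its initial value is $(1,-1)$, which is not among the most slowly decaying ones. The table places the result among its closest predecessors.

\begin{center}\footnotesize
\begin{tabular}{|l||l|l|l|l|}
\hline
& \cite{BJ,LRS} & \cite{BHP} & \cite{BHP3}, additive noise & \textbf{this article}\\
\hline\hline
Dimension & finite & finite & infinite & infinite\\
Drift & nonlinear & nonlinear & linear & nonlinear\\
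Noise & Brownian & layered, $\alpha\in(\frac32,2)$ & L\'evy & stable, $\alpha\in(0,2]$\\
Distance & total variation & total variation & Wasserstein & total variation\\
Scales & $\e$ & $\e$ & $\e$ & $\e^{n(k)}$\\
Limit object & linearization & linearization & the equation itself & nonlinear cascade\\
\hline
\end{tabular}
\end{center}

The proof draws on several known ideas. The weighted dilations come from nilpotent approximation \cite{RS,BS}. Controlling low modes by a regularized Malliavin matrix, while viscosity damps the others, is the method of \cite{HM}. Conditioning on the subordinator follows \cite{Zh,PZZ}, and the iteration over dyadic frequencies is that of Lebeau and Robbiano \cite{LR}.

This iteration requires controlling the modes $|k|\le N$ at a cost much smaller than $e^{N^2}$. We obtain such a bound from a three-balls inequality, Lemma~\ref{lem:three}, which transfers lower bounds from step paths to typical paths of the noise. Its proof uses an analytic family in the manner of Stein \cite{St}. Related dimension-free estimates for Lebesgue measure appear in \cite{NSV}, and analyticity in the noise is used qualitatively in \cite{KNS}. The bounded window comes from a zero--one argument modelled on \cite{Fe,DK}.

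The rest of this section states the results, gives examples, and reduces the theorems to six propositions. Section~\ref{sec:local} proves the propositions. Appendix~\ref{appA} contains the basic estimates for the equation, and Appendix~\ref{appB} the three-balls inequality.

\subsection{\textbf{The setting and the main results}}

\subsubsection{\textbf{The deterministic dynamics $\varphi^x$}}\hfill

Let $\ZZ^2_*=\ZZ^2\setminus\{0\}$ and $e_k(z)=e^{ik\cdot z}$. The state space $H$ consists of the real functions $x=\sum_{k\in\ZZ^2_*}x(k)e_k$ with $\|x\|^2=\sum|x(k)|^2<\infty$. We write $\Pi_\Lambda$ for the projection onto the modes in a symmetric set $\Lambda$, $\Pi_N$ for the projection onto $\{|k|\le N\}$, and $H_N=\Pi_NH$. The Fourier multiplier with symbol $|k|$ is $|\nabla|$.

The transport term is $B(x,x)=-(\nabla^\perp\Delta^{-1}x)\cdot\nabla x$. In symmetrized form,
\[
B(x,y)(k)=\sum_{j+l=k}c(j,l)\,x(j)y(l),\qquad c(j,l)=\tfrac12(j^\perp\cdot l)\big(|l|^{-2}-|j|^{-2}\big).
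\]
The modes $j,l$ \emph{interact} if $c(j,l)\ne0$, that is, if they are not parallel and have different lengths. Since $|c(j,l)|\le\frac12|j+l|(|j|^{-1}+|l|^{-1})$, the Cauchy--Schwarz inequality and the product rule $H^1\cdot L^2\subset H^{-1/2}$ give
\begin{equation}\label{bil}
|B(x,y)(k)|\le|k|\,\|x\|\|y\|,\qquad \big\||\nabla|^{-3/2}B(x,y)\big\|\le C\|x\|\|y\|.
\end{equation}
Both bounds persist when the coefficients $c(j,l)$ are multiplied by numbers in $[0,1]$. The solution of \eqref{NS} with $\e=0$ is denoted by $\varphi^x$.

\subsubsection{\textbf{The stochastic perturbation $\e\,\ud L$}}\hfill

Fix a finite set $\cK=-\cK\subset\ZZ^2_*$ of forced modes and put $E=\Pi_\cK H$.

\begin{hyp}[Stable noise]\label{H1}
We have $L_t=W_{S_t}$, where $W$ is a Brownian motion in $E$ with invertible covariance $\Sigma$. Either $\alpha=2$ and $S_t=t$, or $\alpha\in(0,2)$ and $S$ is an independent $\alpha/2$-stable subordinator.
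\end{hyp}

Consider binary trees labelled by modes, in which every leaf lies in $\cK$ and every other vertex is the sum of its two children, which interact. The \emph{depth} $n(k)$ is the least number of leaves of such a tree with root $k$. Thus $n(k)=1$ exactly on $\cK$, $n(-k)=n(k)$, and
\begin{equation}\label{sub}
|k|\le Cn(k),\qquad n(j+l)\le n(j)+n(l)\quad\text{if $j,l$ interact.}
\end{equation}

\begin{hyp}[Bracket condition]\label{H2}
The depth $n(k)$ is finite for every $k\in\ZZ^2_*$.
\end{hyp}

By \cite[Section 4]{HM}, this holds exactly when $\cK$ generates $\ZZ^2$ and contains two vectors of different lengths. Both hypotheses are assumed from now on, and $\nu>0$ is arbitrary.

\begin{lem}[Critical modes]\label{lem:depth}
Let $\gamma=\max_{|k|^2\le2}n(k)/|k|^2$. Then $n(k)\le\gamma(|k_1|+|k_2|+2)$ and $n(k)\le\gamma|k|^2$ for all $k$. The set $\cC=\{k:n(k)=\gamma|k|^2\}$ of \emph{critical modes} lies in $\{|k|\le2\}$.
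\end{lem}

\begin{proof}
If $p\ge q\ge1$ and $p\ge2$, then $(p-1,q)$ interacts with $(1,0)$. This and its images under the lattice symmetries give, by induction, $n(k)\le\gamma(|k_1|+|k_2|)$ off the axes. On the axes, $(p,0)=(p,1)+(0,-1)$ gives $n(p,0)\le\gamma(|p|+2)$, and likewise for $(0,p)$. The claims follow.
\end{proof}

The proof also shows that Hypothesis~\ref{H2} need only be checked for $|k|^2\le2$. We put
\[
n_*=\min_{k\in\cC}n(k),\qquad \cC_*=\{k\in\cC:n(k)=n_*\},\qquad \kappa=\frac{\nu}{4\gamma}.
\]
Note that $\cC=\cC_*$ if and only if all critical modes have the same length.

\subsubsection{\textbf{The limiting distribution $\mu^\e$ and the cascade}}\hfill

Equation \eqref{NS} has a unique solution $X^{\e,x}$ and at least one invariant distribution (Appendix~\ref{appA}). Define the dilations $(D_\la x)(k)=\la^{n(k)}x(k)$. For $\eta\in(0,1]$, the process $Y=D_{1/\eta}X^{\eta\theta,x}$ solves
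\begin{equation}\label{resc}
\ud Y_t=\big(\nu\Delta Y_t+B^\eta(Y_t,Y_t)\big)\ud t+\theta\,\ud L_t,
\end{equation}
where $B^\eta$ has the coefficients $\eta^{n(j)+n(l)-n(j+l)}c(j,l)$. By \eqref{sub}, the bounds \eqref{bil} hold for $B^\eta$ uniformly in $\eta\in[0,1]$, with the convention $0^0=1$. For $\eta=0$, the equation of each mode involves only itself and finitely many modes of smaller depth. We call this triangular system the \emph{cascade}.

Extend $L$ to a two-sided process. Let $A=0$, or let $\cC=\cC_*$ and $A\in\Pi_\cC H$. Define recursively in the depth
\begin{equation}\label{casc}
\xi^A_t(k)=e^{-\nu|k|^2t}A(k)+\int_{-\infty}^te^{-\nu|k|^2(t-s)}\Big(B^0(\xi^A_s,\xi^A_s)(k)\,\ud s+\ud L_s(k)\Big).
\end{equation}
The integrals converge almost surely. Indeed, induction shows that as $s\to-\infty$ we have $\xi^A_s(k)=O(e^{\kappa n(k)|s|})$ if $A=0$ or $n(k)<n_*$, and $\xi^A_s(k)=O(e^{\nu n(k)|s|/\gamma})$ otherwise. The second rate enters the integrand only when $n(k)>n_*$, and then $n(k)/\gamma<|k|^2$. The process $\xi^0$ is stationary, and $e^{\nu|k|^2s}\xi^A_s(k)\to A(k)$ as $s\to-\infty$ for every $k$.

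\begin{thm}[The scales of the equilibrium]\label{T1}
For all sufficiently small $\e$, equation \eqref{NS} has a unique invariant distribution $\mu^\e$. As $\e\to0$, the finite-dimensional marginals of its image under $D_{1/\e}$ converge to those of $\xi^0_0$. Each $\xi^0_0(k)$ has a density on $\CC$.
\end{thm}

\subsubsection{\textbf{The main results: window cutoff (Thm.~\ref{T2}) and profile cutoff (Thm.~\ref{T3})}}\hfill

Write $\cL(\cdot)$ for the law and $\TV{\mu-\mu'}=\sup_U|\mu(U)-\mu'(U)|$. The function
\[
d^{\e,x}(t)=\TV{\cL(X^{\e,x}_t)-\mu^\e}
\]
is nonincreasing. We set
\[
\ft^x_\e=\inf\{t\ge0:d^{\e,x}(t)\le\tfrac12\},\qquad \ft_\e=\frac\gamma\nu\ln(1/\e).
\]

\begin{defn}
There is a \emph{window cutoff of width one} at times $t_\e\to\infty$ if
\[
\lim_{\rho\to-\infty}\liminf_{\e\to0}d^{\e,x}(t_\e+\rho)=1
\quad\text{and}\quad
\lim_{\rho\to\infty}\limsup_{\e\to0}d^{\e,x}(t_\e+\rho)=0.
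\]
It is a \emph{profile cutoff} if, in addition, $\lim_{\e\to0}d^{\e,x}(t_\e+\rho)$ exists for each $\rho\in\RR$.
\end{defn}

\begin{thm}[Window cutoff for every initial value]\label{T2}
For every $x\in H\setminus\{0\}$ there is a window cutoff of width one at $\ft^x_\e$, and
\[
0<\liminf_{\e\to0}\ft^x_\e/\ft_\e\le\limsup_{\e\to0}\ft^x_\e/\ft_\e\le1 .
\]
\end{thm}

\begin{thm}[The cutoff time and the cutoff profile]\label{T3}
The limit $A^x=\lim_{t\to\infty}e^{-t\nu\Delta}\Pi_{\cC_*}\varphi^x_t$ exists for every $x\in H$, and $\mathcal{O}=\{x:A^x\neq0\}$ is open and dense in $H$.
\begin{enumerate}
\item For $x\in\mathcal{O}$ we have $\ft^x_\e/\ft_\e\to1$. For every $R>0$,
\[
\lim_{\e\to0}\ \sup_{\|x\|\le R}d^{\e,x}(\delta\,\ft_\e)=\begin{cases}1&\text{if }0<\delta<1,\\0&\text{if }\delta>1.\end{cases}
\]
\item If all critical modes have the same length, then every $x\in\mathcal{O}$ has a profile cutoff at $\ft_\e$. The profile is continuous and is given by
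\[
\lim_{\e\to0}d^{\e,x}(\ft_\e+\rho)=G_x(\rho):=\TV{\cL(\xi^{A^x}_\rho)-\cL(\xi^0_0)}.
\]
\end{enumerate}
\end{thm}

\begin{rem}
For $x=0$ the time $\ft^x_\e$ stays bounded, by Proposition~\ref{P3} below. For nonzero $x\notin\mathcal{O}$ we prove the cutoff but give no formula for its location.
\end{rem}

\subsection{\textbf{Examples}}

\subsubsection{\textbf{Four forced modes}}\hfill

Let $\cK=\{\pm(1,0),\pm(1,1)\}$. The interactions
\begin{gather*}
(1,0)+(1,1)=(2,1),\qquad (1,0)+(-1,-1)=(0,-1),\\
(2,1)+(0,-1)=(2,0),\qquad (2,0)+(-1,-1)=(1,-1)
\end{gather*}
show that $n(0,1)=2$, $n(2,0)\le4$ and $n(1,-1)\le5$. Every forced mode has first coordinate $\pm1$, so $n(1,-1)$ is odd. A tree with three leaves would have the leaves $(1,0),(1,0),(-1,-1)$. But $(1,0)$ interacts neither with itself nor with $(0,-1)$. Hence $n(1,-1)=5$. Also $(0,2)=((0,1)+(1,1))+(-1,0)$ has depth at most $4$. Therefore
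\[
\gamma=\tfrac52,\qquad \cC=\{\pm(1,-1)\},
\]
and every $x\in\mathcal{O}$ has a profile cutoff at $\frac5{2\nu}\ln(1/\e)$.

If $\Sigma$ is the identity, translations of the torus preserve the law of $L$ and rotate $A(1,-1)$. In that case $G_x(\rho)=G\big(\rho-\frac1{2\nu}\ln|A^x(1,-1)|\big)$ for a single function $G$.

\subsubsection{\textbf{Agreement and disagreement with the linear prediction}}\hfill

If $\cK$ contains all modes with $|k|^2\le2$, then $\gamma=1$ and $\cC=\{|k|=1\}$. Every $x\in\mathcal{O}$ then has a profile cutoff at the linear time $\nu^{-1}\ln(1/\e)$.

If $\cK=\{\pm(m,1),\pm(m+1,1)\}$ with $m\ge1$, then $(0,1)=(m+1)(m,1)-m(m+1,1)$ forces $\gamma\ge2m+1$. So the cutoff time can exceed the linear time by an arbitrarily large factor.

\subsection{\textbf{Global steps of the proofs of Theorems~\ref{T1}, \ref{T2} and \ref{T3}}}

\subsubsection{\textbf{The homogeneous norm}}\hfill

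Throughout, $\ell=\ln(1/\e)$. A family of real random variables is called \emph{tight} if it is bounded in probability as $\e\to0$. Limits in $\e$ may be taken along any sequence, and initial states are independent of the driving noise. Put
\[
[x]=\sup_k|x(k)|^{1/n(k)},\qquad \|x\|_\la=\|D_{1/\la}x\|.
\]
Then $[D_\la x]=\la[x]$. Since $\sum_k4^{-n(k)}<\infty$,
\begin{equation}\label{norms}
\|x\|_\la\le1\ \Longrightarrow\ [x]\le\la,\qquad\quad [x]\le\la/2\ \Longrightarrow\ \|x\|_\la\le C[x]/\la .
\end{equation}
Let
\[
Z_t=\int_0^te^{(t-s)\nu\Delta}\ud L_s,\qquad Z^*_t=1+\sup_{s\le t}e^{-\kappa(t-s)}\|Z_s\|.
\]
The moments $\EE\sup_{i\le s\le i+1}\|Z_s\|^{\alpha/2}$ are bounded in $i$. Consequently $(Z^*_t)_{t\ge0}$ is bounded in probability, and
\[
\Omega_\e=\Big\{\sup_{s\le\ell^2}\|Z_s\|\le\ell^{6/\alpha}\Big\}\quad\text{satisfies}\quad\PP(\Omega_\e)\to1.
\]
The idea of the proof is that $X_t$ is close to equilibrium once $[X_t]$ is of order $\e$, and not before.

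\subsubsection{\textbf{The key estimates}}\hfill

Let $P^{\eta,\theta}_t$ be the transition kernel of \eqref{resc} on the space of sequences $(y(k))_k$ with $y(-k)=\overline{y(k)}$. For $\eta>0$, states outside $D_{1/\eta}H$ are left fixed. The kernel of \eqref{NS} is $P^{1,\e}_t$. For $R\eta\le1$, the map $D_{1/R}$ conjugates $P^{\eta,\theta}_t$ to $P^{R\eta,\theta/R}_t$.

\begin{prop}[Smoothing, uniformly in the scale]\label{P1}
For all $R,\theta,\sigma,\delta>0$ there is $C$ such that, for all $\eta\in[0,1]$ and $\|y\|,\|y'\|\le R$,
\[
\TV{P^{\eta,\theta}_\sigma(y,\cdot)-P^{\eta,\theta}_\sigma(y',\cdot)}\le C\|y-y'\|+\delta .
\]
\end{prop}

For $\eta=1$ this is a strong Feller property. The cutoff requires the uniformity down to $\eta=0$. The next corollary takes the place of a comparison with a linear process.

\begin{cor}\label{corE}
Let $Y_i\to Y$ coordinatewise in probability, with $([Y_i])_i$ bounded in probability, and let $0\le\eta_i\to0$. Then $\TV{\cL(Y_i)P^{\eta_i,1}_\sigma-\cL(Y)P^{\eta_i,1}_\sigma}\to0$ for every $\sigma>0$.
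\end{cor}

\begin{proof}
Choose $R$ such that $[Y_i],[Y]\le R/2$ with probability at least $1-\delta$. On this event $\|Y_i\|_R$ and $\|Y\|_R$ are bounded by a constant, and $\|Y_i-Y\|_R\to0$ in probability by dominated convergence. Apply Proposition~\ref{P1} with $(\eta,\theta)=(R\eta_i,1/R)$.
\end{proof}

Call $a\ge\kappa$ \emph{admissible} if $an(k)\ne\nu|k|^2$ for all $k$. The set $\Lambda_a=\{k:an(k)>\nu|k|^2\}$ is finite, and it is empty for $a<\nu/\gamma$.

\begin{prop}[Determining modes]\label{P2}
Let $a$ be admissible, let $X=X^\e$ solve \eqref{NS} with $\|X_0\|$ tight, and let $t=t(\e)\le\ell^2$ satisfy $t-\ell/a\to\infty$. Then, with probability tending to one,
\[
[X_s]\le C_ae^{a(t-s)}\big([\Pi_{\Lambda_a}X_t]+\e Z^*_t\big)\qquad\text{for all }s\in[t-\ell/a,t].
\]
\end{prop}

\begin{prop}[Coupling at the fine scales]\label{P3}
Let $X,X'$ solve \eqref{NS} with $[X_0]/\e$ and $[X'_0]/\e$ tight. Then $\lim_{T\to\infty}\limsup_{\e\to0}\TV{\cL(X_T)-\cL(X'_T)}=0$.
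\end{prop}

\begin{prop}[A zero--one law]\label{P4}
Fix $x\in H$, a finite symmetric set $\Lambda$, $R\ge1$ and $p\in(0,\frac12)$. There is $R'$ such that, for small $\e$ and all $t\le\ell^2$,
\[
\PP\big([\Pi_\Lambda X^{\e,x}_t]\le R\e\big)\ge p\quad\Longrightarrow\quad\PP\big([\Pi_\Lambda X^{\e,x}_t]\le R'\e\big)\ge1-p .
\]
\end{prop}

\begin{prop}[The critical modes]\label{P5}
The limit $A^x$ exists, and $x\mapsto A^x$ is real analytic and not identically zero. For each $x$ there is $C$ such that, for $k\in\cC_*$, $\rho\in\RR$ and $\e\le\e_0(x,\rho)$,
\[
\big|\e^{-n_*}X^{\e,x}_{\ft_\e+\rho}(k)-e^{-\nu|k|^2\rho}A^x(k)\big|\le C\,(Z^*_{\ft_\e+\rho})^{n_*}\qquad\text{on }\Omega_\e .
\]
\end{prop}

\begin{prop}[Convergence to the cascade]\label{P6}
Consider either of two cases.
\begin{enumerate}
\item $X$ is a stationary solution of \eqref{NS}, $t_\e=\ell^2/2$ and $A=0$.
\item $\cC=\cC_*$, $X=X^{\e,x}$, $t_\e=\ft_\e$ and $A=A^x$.
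\end{enumerate}
Drive $X$ by $L_{\cdot-t_\e}-L_{-t_\e}$ and put $Y^\e_\rho=D_{1/\e}X_{t_\e+\rho}$. For each compact interval $I$, the variable $\sup_{\rho\in I}[Y^\e_\rho]$ is tight, and $\sup_{\rho\in I}|Y^\e_\rho(k)-\xi^A_\rho(k)|\to0$ in probability for every $k$.
\end{prop}

\subsubsection{\textbf{Conclusion of the proofs}}

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $\mu^\e$ be any family of invariant distributions. The norm is tight under $\mu^\e$ by Lemma~\ref{A2}. Proposition~\ref{P2} with $a=\nu/(2\gamma)$ and $t=\ell^2$ shows that
\begin{equation}\label{stat}
[\,\cdot\,]/\e\ \text{ is tight under }\mu^\e .
\end{equation}
By Proposition~\ref{P3}, any two such families merge in total variation as $\e\to0$. Non-uniqueness would produce two mutually singular invariant distributions, so it is excluded for small $\e$. The convergence is Proposition~\ref{P6}(1).

Adding $se_k+\bar se_{-k}$ to the initial state of the cascade shifts its $k$-th coordinate at time $1$ by $e^{-\nu|k|^2}s$. By Corollary~\ref{corE} with $\eta_i=0$, the translates of $\cL(\xi^0_0(k))$ are continuous in total variation. Hence this law is absolutely continuous.
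\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $\kappa\le a<\nu/\gamma$ and $t=\ell/a+\sqrt\ell$. By Proposition~\ref{P2}, $[X^{\e,x}_t]/\e$ is tight, also if $x$ varies with $\e$ in a bounded set. Proposition~\ref{P3} and \eqref{stat} then give
\begin{equation}\label{upper}
\sup_{\|x\|\le R}d^{\e,x}(\delta\,\ft_\e)\to0\qquad\text{for all }\delta>1,\ R>0.
\end{equation}
Fix $x\ne0$. By Lemma~\ref{A1}(2),(3) there is $c_x>0$ such that $\|X^{\e,x}_{c_x\ell}\|\ge\sqrt\e$ on $\Omega_\e$ for small $\e$. On the other hand, $\|\cdot\|/\e$ is tight under $\mu^\e$ by \eqref{norms} and \eqref{stat}. Hence $d^{\e,x}(c_x\ell)\to1$, and the bounds on $\ft^x_\e$ follow.

\emph{Claim.} If $p>0$ and the times $t=t(\e)\in[c_x\ell/2,\ell^2]$ satisfy $d^{\e,x}(t)\le1-p$, then $\lim_{T\to\infty}\limsup_{\e\to0}d^{\e,x}(t+T)=0$.

Indeed, \eqref{stat} yields $R$ with $\PP([X^{\e,x}_t]\le R\e)\ge p/2$. Choose an admissible $a>2/c_x$. Proposition~\ref{P4}, applied with arbitrarily small values of its parameter $p$, shows that $[\Pi_{\Lambda_a}X^{\e,x}_t]/\e$ is tight. By Proposition~\ref{P2}, so is $[X^{\e,x}_t]/\e$. Proposition~\ref{P3} proves the claim.

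The choice $t=\ft^x_\e+1$ gives the limit $\rho\to\infty$. Suppose the limit $\rho\to-\infty$ fails. Then there are $p>0$ and $\e_j\to0$ such that $t_j=\ft^x_{\e_j}-j\ge\frac{c_x}2\ln(1/\e_j)$ and $d^{\e_j,x}(t_j)\le1-p$. The claim provides $T$ with $d^{\e_j,x}(t_j+T)<\frac12$ for all large $j$. For $j>T$ this contradicts the definition of $\ft^x_{\e_j}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
The set $\mathcal{O}$ is open and dense by Proposition~\ref{P5} and the identity theorem. Let $x\in\mathcal{O}$ and choose $k$ with $A^x(k)\ne0$. The $k$-th coordinate divided by $\e^{n_*}$ is tight under $\mu^\e$. Proposition~\ref{P5} therefore gives
\begin{equation}\label{lower}
\lim_{\rho\to-\infty}\liminf_{\e\to0}d^{\e,x}(\ft_\e+\rho)=1.
\end{equation}
Together with \eqref{upper} this proves (1).

Now let $\cC=\cC_*$ and $A=A^x$. Total variation is invariant under $D_{1/\e}$ and lower semicontinuous under convergence of finite-dimensional marginals. So Proposition~\ref{P6} gives $\liminf_\e d^{\e,x}(\ft_\e+\rho)\ge G_x(\rho)$. For $\sigma>0$, apply Corollary~\ref{corE} to both processes of Proposition~\ref{P6} at time $\rho-\sigma$. This gives
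\[
d^{\e,x}(\ft_\e+\rho)\le\TV{\cL(\xi^A_{\rho-\sigma})P^{\e,1}_\sigma-\cL(\xi^0_0)P^{\e,1}_\sigma}+o(1)\le G_x(\rho-\sigma)+o(1).
\]
The coordinates of $\xi^A$ are continuous in probability, and $[\xi^A]$ is locally bounded by Proposition~\ref{P6}. Since $\cL(\xi^A_\rho)=\cL(\xi^A_{\rho-1})P^{0,1}_1$, Corollary~\ref{corE} with $\eta_i=0$ shows that $G_x$ is continuous. Letting $\sigma\to0$ identifies the limit. Finally $G_x(-\infty)=1$ by \eqref{lower}, and $G_x(\infty)=0$ by Proposition~\ref{P3}, because $[X^{\e,x}_{\ft_\e}]/\e$ is tight.
\end{proof}

\section{\textbf{The local results (Prop.~\ref{P1}--\ref{P6}) in the proofs of the main theorems}}\label{sec:local}

\subsection{\textbf{Smoothing, uniformly in the scale (Proposition~\ref{P1})}}\hfill

Fix $R$ and $\theta$, and let $N$ be a large integer. All constants in this subsection are independent of $N$ and of $\eta\in[0,1]$. Put $b=\nu^{-1}\ln20$ and
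\[
M=N^4,\qquad T_1=bN^{-2},\qquad T_2=N^{-9},\qquad \tau=N^{-19},\qquad \beta=e^{-N^{3/2}}.
\]
Let $F(y)=\nu\Delta y+\Pi_MB^\eta(y,y)$ on $H_M$. By \eqref{bil}, $F$ and its derivatives are $O(M^2)$ on bounded subsets of the complexification of $H_M$. For $y\in H_M$ in a fixed bounded set and an $E$-valued path $f$, solve
\begin{equation}\label{gal}
\dot v=F(v+f),\quad v_0=y,\qquad\qquad \dot\Theta=-\Theta\,F'(v+f),\quad\Theta_0=I .
\end{equation}
Then $v+f$ is the Galerkin solution driven by $f$, and $\Theta$ is the inverse of its Jacobian. Note that $T_2M^2=1/N$. As long as $\int_0^s(1+\|f\|^2)\le5T_2$, Picard iteration gives
\[
v_s=y+O(1/N),\qquad\Theta_s=I+O(1/N).
\]
It also applies to complex $f\in L^2$ and shows that $\Theta$ is holomorphic in $f$. The scalar product is extended bilinearly, and $*$ denotes the transpose.

\subsubsection{\textbf{Step 1: Observability along a step path}}

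\begin{lem}\label{lem:step}
Let $\phi\in H_M$ satisfy $\|\phi\|\le2$ and $\|\Pi_N\phi\|\ge\frac1{40}$. There is a step function $g:[0,1]\to E$ with $g_0=0$ and total variation at most $1$ such that, for $f_s=\theta\tau^{1/\alpha}g_{s/\tau}$,
\[
\sup_{s\le\tau}\|\Pi_\cK\Theta_s^*\phi\|\ge e^{-CN\ln N}.
\]
\end{lem}

\begin{proof}
Let $\fm\le4$ be the supremum of the left-hand side over all such $g$. Regard an orthonormal basis of $E$ as a family of constant vector fields. Let $V_0$ be one of them. Let each of $V_1,\dots,V_q$, with $q\le CN$, be either $F$ or one of them. Put
\[
\Phi_s=e^{s_qV_q}\circ\dots\circ e^{s_1V_1},\qquad \Psi(s)=\langle\phi,\Phi_s'(y)^{-1}V_0\rangle,\qquad s_*=N^{-21-19/\alpha}.
\]
Flowing along a constant field amounts to a jump of $f$, and $qs_*\le\min(\tau,\theta\tau^{1/\alpha})$. Hence $|\Psi|\le\fm$ on $[0,s_*]^q$. Since $qs_*M^2\to0$, the function $\Psi$ is holomorphic and bounded by $4$ on the polydisc $\{|s_i|<7s_*\}$.

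Take a complex $s$ with all $|s_i|\le s_*/2$. Write $s_i=\frac{s_*}2(1+u_i)$, so that $|u_i|\le2$. Consider the curve
\[
s_i(z)=\tfrac{s_*}2\big(1+z\operatorname{Im}u_i-z^2\operatorname{Re}u_i\big),\qquad|z|<2 .
\]
It stays in the polydisc, lies in $[0,s_*]^q$ for $z\in[-\frac14,\frac14]$, and passes through $s$ at $z=\sqrt{-1}$. The two-constants theorem in the slit disc gives $|\Psi(s)|\le4\fm^\omega$ with an absolute constant $\omega>0$. By Cauchy's estimate,
\begin{equation}\label{brk}
\big|\langle\phi,[V_1,[V_2,\dots[V_q,V_0]]](y)\rangle\big|=|\partial_1\cdots\partial_q\Psi(0)|\le N^{CN}\fm^\omega .
\end{equation}

Let $|k|\le N$ and take a tree for $k$ with $n(k)\le CN$ leaves. Its subtrees are minimal as well, so $n(j+l)=n(j)+n(l)$ at each branching. Its labels have length at most $CN\le M$. Therefore, at each branching and \emph{for every $\eta$},
\[
[e_l,[e_j,F]]=2c(j,l)\,e_{j+l},\qquad|2c(j,l)|\ge(CN)^{-4}.
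\]
So $e_k$ is a multiple, with factor at most $N^{CN}$, of an iterated bracket of length $2n(k)-1$ in $F$ and the $e_j$, $j\in\cK$.

By antisymmetry this bracket equals $\pm\operatorname{ad}_{U_1}\cdots\operatorname{ad}_{U_r}e_j$, where $e_j$ is one of the leaves and the $U_i$ are brackets. Expand each $\operatorname{ad}_{U_i}$ using $\operatorname{ad}_{[U,U']}=[\operatorname{ad}_U,\operatorname{ad}_{U'}]$, and expand the leaves in the basis of $E$. We obtain at most $C^N$ brackets of the form \eqref{brk}, with coefficients of modulus at most $C^N$. Thus $|\langle\phi,e_k\rangle|\le N^{CN}\fm^\omega$ for all $|k|\le N$. Since $\|\Pi_N\phi\|\ge\frac1{40}$, the lemma follows.
\end{proof}

\subsubsection{\textbf{Step 2: Observability along the noise}}

\begin{lem}\label{lem:mall}
Let $f=\theta L$ in \eqref{gal}. Outside an event whose probability tends to $0$ as $N\to\infty$, uniformly in $y$ and $\eta$, the following holds. If $\sup_{s\le T_2}\|f_s\|\le2$, then every $\phi\in H_M$ with $\|\Pi_N\phi\|\ge\|\phi\|/20$ satisfies
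\[
\sup_{s\le T_2}\|\Pi_\cK\Theta_s^*\phi\|\ge\beta\|\phi\|.
\]
\end{lem}

\begin{proof}
Fix such a $\phi$ of norm one. Split $[0,T_2]$ into $N^{10}$ intervals of length $\tau$. Condition on the past at the left endpoint $s'$ of one of them, and assume $\sup_{s\le s'}\|f_s\|\le2$. The current state is bounded, and $\phi'=\Theta_{s'}^*\phi$ satisfies the assumptions of Lemma~\ref{lem:step}.

We have $\Theta_{s'+s}^*\phi=\tilde\Theta_s^*\phi'$, where $\tilde\Theta$ solves \eqref{gal} from the current state, with the new increments as driving path. These increments have the law of $\theta\tau^{1/\alpha}L_{\cdot/\tau}$. The map
\[
\Gamma(g)=\tfrac14\big(\Pi_\cK\tilde\Theta_s^*\phi'\big)_{s\le\tau},\qquad\text{with driving path }\theta\tau^{1/\alpha}g_{\cdot/\tau},
\]
takes values in the continuous functions on $[0,\tau]$. For large $N$ it is holomorphic and bounded by $1$ on the ball of Lemma~\ref{lem:three}. That lemma and Lemma~\ref{lem:step} show that, with conditional probability at least $c_0$,
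\[
\sup_{s\le\tau}\|\Pi_\cK\Theta_{s'+s}^*\phi\|\ge e^{-CN\ln N}\ge2\beta .
\]
So the probability that $\sup\|f\|\le2$ and this fails in every interval is at most $(1-c_0)^{N^{10}}$.

Since $\dim H_M\le CN^8$, the unit vectors under consideration have a $\beta/2$-net of cardinality at most $\exp(CN^{19/2})$. A union bound and $\|\Theta_s\|\le2$ finish the proof.
\end{proof}

\subsubsection{\textbf{Step 3: A gradient estimate for one block}}\hfill

Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Put $T=T_1+T_2$, $f=\theta L$ and $\chi_1=\chi(\sup_{s\le T}\|f_s\|)$. For $\psi\in C^1_b(H)$ define
\[
Q_N\psi(y)=\chi\big((\|y\|-R)_+\big)\,\EE[\chi_1\psi(Y_T)],
\]
where $Y$ solves \eqref{resc} from $y$. By Lemma~\ref{A3}, $Q_N\psi\in C^1_b(H)$. Clearly $\|Q_N\psi\|_\infty\le\|\psi\|_\infty$.

\begin{lem}\label{lem:block}
For large $N$,
\[
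\|\nabla Q_N\psi\|_\infty\le e^{CN^{3/2}}\|\psi\|_\infty+\tfrac12\|\nabla\psi\|_\infty .
\]
\end{lem}

\begin{proof}
Let $J_{s,t}$ be the Jacobian of \eqref{resc}. It suffices to bound $\EE[\chi_1\nabla\psi(Y_T)J_{0,T}u]$ for $\|y\|\le R+1$ and $\|u\|=1$. We work on the event $\{\sup_{s\le T}\|f_s\|<1\}$.

\emph{Dissipation.} By \eqref{short1} and the choice of $b$,
\[
J_{0,T_1}u=u_1+u_2,\qquad u_1=\Pi_Ne^{T_1\nu\Delta}u,\quad\|u_1\|\le1,\quad\|u_2\|\le\tfrac1{10}.
\]

\emph{Galerkin approximation.} Start the Galerkin system at time $T_1$ from $\Pi_MY_{T_1}$ and drive it by the increments of $f$. Denote its Jacobian by $\hat J_{s,t}$, and put $\Theta_s=\hat J_{T_1,s}^{-1}$ for $s\in[T_1,T]$. Let $u'\in H_N$ be a unit vector and $T_1\le s\le t\le T$.

By \eqref{short2} with $\varsigma=T_1$, the parts of $Y_t$ and $J_{s,t}u'$ outside $H_M$ are $O(e^{-T_1M})=O(e^{-bN^2})$. So their projections onto $H_M$ solve the Galerkin equation and its linearization up to errors $O(M^{3/2}e^{-bN^2})$. Gr\"onwall's lemma and $T_2M^2\le1$ give
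\begin{equation}\label{galerr}
\|(J_{s,T}-\hat J_{s,T})u'\|\le Ce^{-bN^2}.
\end{equation}

\emph{The control.} Split $(T_1,T]$ into $m=\lceil\beta^{-2}\rceil$ equal intervals $I_i$. Write $f(I_i)$ and $S(I_i)$ for the increments. Condition on $S$, on $f|_{[0,T_1]}$, and on the bridges of $W$ over the intervals corresponding to the $I_i$. Then the $f(I_i)$ are independent centered Gaussian vectors with covariances $\theta^2S(I_i)\Sigma$. Let $\partial_h$ be the derivative with respect to these vectors in the direction $h\in E^m$. We have
\[
\partial_hY_T=\sum_i\int_{I_i}J_{s,T}h_i\,\frac{\ud S_s}{S(I_i)} .
\]
Define $\cA:E^m\to H_M$, the control $h$, and the residual $\phi$ by
\[
\cA h=\sum_i\int_{I_i}\Theta_sh_i\,\frac{\ud S_s}{S(I_i)},\qquad h=\cA^*\Big(\cA\cA^*+\frac{\beta^2}{80}\Big)^{-1}u_1,\qquad\phi=u_1-\cA h .
\]
Then $\|h\|\le C/\beta$, and $(\cA\cA^*+\frac{\beta^2}{80})\phi=\frac{\beta^2}{80}u_1$. Taking the scalar product with $\phi$ gives
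\begin{equation}\label{tik}
\|\phi\|^2+80\beta^{-2}\|\cA^*\phi\|^2=\langle\phi,u_1\rangle\le\|\Pi_N\phi\|.
\end{equation}
In particular $\|\phi\|\le1$.

We claim that $\|\phi\|\le\frac1{20}$ outside the exceptional event of Lemma~\ref{lem:mall}. If $\|\Pi_N\phi\|<\|\phi\|/20$, this is immediate from \eqref{tik}. Otherwise the lemma applies. Since $\Theta$ is $CM^2$-Lipschitz in time and $|I_i|\le\beta^2$, it gives $\|\cA^*\phi\|\ge\beta\|\phi\|/2$. Then \eqref{tik} again yields $\|\phi\|\le\frac1{20}$.

Next, $\hat J_{s,T}=\hat J_{T_1,T}\Theta_s$ and $e^{-bN^2}\sqrt m\,\|h\|\to0$. So \eqref{galerr} gives
\[
J_{0,T}u-\partial_hY_T=\hat J_{T_1,T}\,\phi+J_{T_1,T}\,u_2+o(1).
\]
Both operators on the right have norm at most $2$. Hence, for large $N$,
\begin{equation}\label{half}
\EE\big[\chi_1\|J_{0,T}u-\partial_hY_T\|\big]\le\tfrac2{20}+\tfrac2{10}+o(1)\le\tfrac12 .
\end{equation}

\emph{Integration by parts.} The operator $\cA$ and its derivative with respect to each $f(I_i)$ are $O(\sqrt m)$. So $\chi_1h$ is a compactly supported Lipschitz function of $(f(I_i))_i$, whose supremum and Lipschitz constant are at most $e^{CN^{3/2}}$. Finite-dimensional Gaussian integration by parts gives
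\[
\EE[\chi_1\nabla\psi(Y_T)\partial_hY_T]=\EE\Big[\psi(Y_T)\sum_i\Big(\frac{\langle\chi_1h_i,\Sigma^{-1}f(I_i)\rangle}{\theta^2S(I_i)}-\operatorname{div}_{f(I_i)}(\chi_1h_i)\Big)\Big].
\]
By scaling, $\EE[\|f(I_i)\|/S(I_i)]=C(m/T_2)^{1/\alpha}$. Thus the right-hand side is bounded by $e^{CN^{3/2}}\|\psi\|_\infty$. Together with \eqref{half} this proves the lemma.
\end{proof}

\subsubsection{\textbf{Step 4: Iteration over dyadic frequencies}}

\begin{proof}[Proof of Proposition~\ref{P1}]
For $N=N_0,2N_0,4N_0,\dots$, in this order, take $\lceil N^{7/4}\rceil$ consecutive blocks with parameter $N$. Let $N_i$ be the parameter of the $i$-th block and $\sigma_i$ its final time. Then $\sigma_i\uparrow\sigma'\le CN_0^{-1/4}$. Lemma~\ref{lem:block} shows that $U_j=Q_{N_1}\cdots Q_{N_j}$ satisfies
\[
\|\nabla U_j\psi\|_\infty\le\|\psi\|_\infty\sum_{i\ge1}2^{1-i}e^{CN_i^{3/2}}+2^{-j}\|\nabla\psi\|_\infty .
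\]
The series converges, because $i\ge(N_i/2)^{7/4}$ whenever $N_i>N_0$.

Let $\Omega'=\{\sup_{s\le\sigma'}\|\theta L_s\|\le\frac14\}$. Choose $N_0$ so large that $\sigma'\le\sigma$ and $\PP(\Omega')\ge1-\delta/3$. By \eqref{short1} we may also assume that on $\Omega'$ the solutions $Y,Y'$ from $y,y'$ have norm at most $R+\frac12$ up to time $\sigma'$. All cutoff factors then equal $1$ on $\Omega'$. For $\psi\in C^1_b(H)$ with $0\le\psi\le1$, the Markov property gives
\[
\big|U_j\psi(y)-\EE[\psi(Y_{\sigma_j});\Omega']\big|\le\delta/3,
\]
and likewise for $y'$. Almost surely $L$ does not jump at $\sigma'$. Letting $j\to\infty$ we get
\[
\big|\EE[\psi(Y_{\sigma'})-\psi(Y'_{\sigma'});\Omega']\big|\le C\|y-y'\|+2\delta/3 .
\]
The bound does not involve $\nabla\psi$, so it extends to all Borel functions $\psi$ with values in $[0,1]$. The complement of $\Omega'$ contributes at most $\delta/3$. Finally, the distance does not increase between the times $\sigma'$ and $\sigma$.
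\end{proof}

\subsection{\textbf{Determining modes and coupling (Propositions~\ref{P2} and \ref{P3})}}\hfill

Write the solution of \eqref{NS} as $w=v+\zeta$ with $\zeta=\e Z$. Then
\begin{equation}\label{path}
\dot v=\nu\Delta v+B(w,w).
\end{equation}
The next lemma is deterministic. It holds for any bounded path $\zeta$ in $E$, and also for complex solutions. For $q\in\{1,2,\dots,\infty\}$ let
\[
n_q=\min(n,q),\qquad \|x\|^2_{\la,q}=\sum_k\la^{-2n_q(k)}|x(k)|^2 .
\]
The truncated depth $n_q$ is again subadditive on interacting pairs.

\begin{lem}[A dichotomy in moving weights]\label{lem:dich}
Suppose $an_q(k)\ne\nu|k|^2$ for all $k$, where $a>0$, and let $\Lambda=\{k:an_q(k)>\nu|k|^2\}$. There is $r=r(a,q)\in(0,\frac1{10}]$ with the following property. Let $w$ solve \eqref{path} on $[s_0,t]$, let $\la\in(0,1]$, and put $\la(s)=\min(1,\la e^{a(t-s)})$. Assume that each of
\[
\sup_s\|w_s\|,\qquad\sup_s\|\zeta_s\|/\la(s),\qquad\|w_{s_0}\|_{\la(s_0),q},\qquad\|\Pi_\Lambda w_t\|_{\la,q}
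\]
is at most $r$. Then $\|w_s\|_{\la(s),q}\le10r$ on $[s_0,t]$.

If moreover $\Lambda=\emptyset$, $\la(s_0)<1$, and $w'$ is a second such solution with the same $\zeta$, then $\|w_t-w'_t\|_{\la,q}\le2\|w_{s_0}-w'_{s_0}\|_{\la(s_0),q}$.
\end{lem}

\begin{proof}
First let $q<\infty$, and put $m(\la)=\sup_s\|w_s\|_{\la(s),q}$. Let $[s',t]$ be the part of $[s_0,t]$ on which $\la e^{a(t-s)}\le1$. On $[s_0,s']$ the weighted norm is at most $r$ by assumption. On $[s',t]$ set
\[
y_s(k)=\la(s)^{-n_q(k)}w_s(k),\qquad\tilde\zeta_s=\zeta_s/\la(s).
\]
Then
\[
\tfrac{\ud}{\ud s}(y-\tilde\zeta)(k)=\big(an_q(k)-\nu|k|^2\big)(y-\tilde\zeta)(k)+\tilde B_s(y,y)(k),
\]
where $\tilde B_s$ satisfies \eqref{bil} by subadditivity. Also $|an_q(k)-\nu|k|^2|\ge c|k|^2$ for all $k$.

Integrate the modes outside $\Lambda$ forward from $s'$, and those in $\Lambda$ backward from $t$. Since $\int_0^\infty\sup_k|k|^{3/2}e^{-c|k|^2s}\ud s<\infty$, we obtain
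\[
m(\la)\le5r+Cm(\la)^2 .
\]
The assumptions remain true for each $\la'\in[\la,1]$. The function $m$ is continuous because $q<\infty$, and $m(1)\le r$. If $100Cr<5$, then $m$ cannot take the value $10r$. Hence $m(\la)<10r$.

For $q=\infty$, apply this with large finite $q$. The set $\Lambda$ and the constant $c$ are then independent of $q$, and we conclude by monotone convergence.

For the last assertion, the same integration gives
\[
\sup_s\|y_s-y_s'\|\le\|y_{s_0}-y'_{s_0}\|+Cr\sup_s\|y_s-y_s'\| .
\]
It suffices to decrease $r$ so that $Cr\le\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P2}]
Take $q=\infty$ and $s_0=t-\ell/a$. Since $s_0\to\infty$, Lemma~\ref{A1}(1) shows that the suprema of $\|X_s\|$ and $\|\e Z_s\|$ over $[s_0,t]$ tend to $0$ in probability. Put
\[
\la=C_a\big([\Pi_{\Lambda_a}X_t]+\e Z^*_t\big).
\]
Here $C_a\ge1/r$ is so large that $\|\Pi_{\Lambda_a}X_t\|_\la\le r$, which is possible by \eqref{norms}. With probability tending to one we have $\e\le\la\le1$, and so $\la(s_0)=1$. Also
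\[
\|\e Z_s\|\le\e Z_t^*e^{\kappa(t-s)}\le r\la e^{a(t-s)}.
\]
Lemma~\ref{lem:dich} and \eqref{norms} give $[X_s]\le\la(s)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P3}]
Drive both solutions by the same noise. Take $q=\infty$ and $a=\nu/(2\gamma)$, so that $\Lambda=\emptyset$. Given $\delta>0$, choose $R$ and $R_1$ such that, for every $T$ and small $\e$, the event
\[
Z^*_T\le rR,\qquad[X_0]\le R_1\e,\qquad[X_0']\le R_1\e
\]
has probability at least $1-\delta$.

On this event we apply Lemma~\ref{lem:dich} on $[0,T]$ with $\la=R\e$. Fix a large $T$ and let $\e$ be small. By \eqref{norms}, both initial states have $\|\cdot\|_{\la(0)}$-norm at most $CR_1e^{-aT}/R\le r$. By Lemma~\ref{A1}(1), both solutions have norm $O(\e)$ on $[0,T]$. So the lemma applies. It shows that $D_{1/\la}X_T$ and $D_{1/\la}X'_T$ lie in the unit ball, at distance at most $CR_1e^{-aT}/R$.

Proposition~\ref{P1} with $(\eta,\theta,\sigma)=(R\e,1/R,1)$ now yields
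\[
\limsup_{\e\to0}\TV{\cL(X_{T+1})-\cL(X'_{T+1})}\le C_\delta e^{-aT}+2\delta,
\]
where $C_\delta$ does not depend on $T$. Let $T\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{\textbf{The zero--one law (Proposition~\ref{P4})}}

\begin{proof}[Proof of Proposition~\ref{P4}]
Let $\bar n=\max_\Lambda n$. By Lemma~\ref{A1}(2), the vector $(\e^{-n(k)}X^{\e,x}_t(k))_{k\in\Lambda}$ is, on $\Omega_\e$, a holomorphic function of $\zeta=\e Z\mathbf{1}_{[0,t]}$. Let $U(Z)$ be its Taylor polynomial of degree $\bar n$ at $\zeta=0$. On $\Omega_\e$ the remainder is at most
\[
C\e^{-\bar n}(\e\ell^{6/\alpha})^{\bar n+1}=o(1),
\]
uniformly in $t\le\ell^2$. Put $\pi(\varrho)=\PP(\max_k|U(Z)(k)|\le\varrho)$. It suffices to prove that $\pi(\varrho)\ge p/2$ implies $\pi(C\varrho)\ge1-p/2$, with $C$ depending only on $p$, $\bar n$ and $\alpha$.

Let $Z'$ be an independent copy of $Z$. By stability, $Z^u=u^{1/\alpha}Z+(1-u)^{1/\alpha}Z'$ has the law of $Z$ for each $u\in[0,1]$. Each coordinate of $u\mapsto U(Z^u)$ lies in the finite-dimensional space
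\[
\mathcal{V}=\operatorname{span}\{u^{i/\alpha}(1-u)^{j/\alpha}:i+j\le\bar n\}.
\]
Its elements are continuous on $[0,1]$ and analytic on $(0,1)$. Hence for each $p'>0$ there is $C'$ with the following property: if $g\in\mathcal{V}$ and $|g|\le\varrho$ on a set of measure $p'$, then $\sup|g|\le C'\varrho$. Otherwise, compactness of the unit sphere of $\mathcal{V}$ would produce a nonzero element vanishing on a set of positive measure.

The random set $\{u:\max_k|U(Z^u)(k)|\le\varrho\}$ has expected measure $\pi(\varrho)$. So its measure is at least $p'$ with probability at least $\pi(\varrho)-p'$. In that case both $U(Z)$ and $U(Z')$ are bounded by $C'\varrho$. By independence,
\[
\pi(C'\varrho)^2\ge\pi(\varrho)-p' .
\]
Choose $p'$ so small that $\sqrt{s-p'}\ge s+p'$ for all $s\in[p/2,1-p/2]$. At most $\lceil1/p'\rceil$ iterations then raise $\pi$ from $p/2$ to $1-p/2$.
\end{proof}

\subsection{\textbf{The critical modes and the cascade (Propositions~\ref{P5} and \ref{P6})}}

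\begin{proof}[Proof of Proposition~\ref{P5}]
Let $k\in\cC_*$ and $q=\max(1,n_*-1)$. We choose $a\ge\kappa$ such that
\[
an_q(j)<\nu|j|^2\ \text{ for all }j,\qquad a(q+1)>\nu|k|^2 .
\]
If $n_*\ge2$, truncation lowers the depth of every critical mode, so any $a$ slightly larger than $\nu/\gamma$ works. If $n_*=1$, then $\gamma=|k|=1$, and any $a\in(\nu/2,\nu)$ works.

By Lemma~\ref{A1}(1) there is $s_1$ such that, on $\Omega_\e$ and for small $\e$, we have $\|X_s\|\le r$ on $[s_1,\ell^2]$. Apply Lemma~\ref{lem:dich} on $[s_1,s]$ with
\[
\la=\min\big(1,\ e^{-a(s-s_1)}+\e Z^*_s/r\big).
\]
It gives $\|X_s\|_{\la,q}\le1$. If $j,l$ interact and $j+l=k$, then $n_q(j)+n_q(l)\ge q+1$. Therefore $|B(X_s,X_s)(k)|\le|k|\la^{q+1}$. So, on $\Omega_\e$,
\begin{equation}\label{Bk}
|B(X_s,X_s)(k)|\le C\big(e^{-a(q+1)s}+(\e Z^*_s)^{n_*}\big),\qquad0\le s\le\ell^2 .
\end{equation}

The same argument with $\zeta=0$ gives this bound for $\varphi^{x'}$, for all $s\ge0$ and without the second term. By Lemma~\ref{A1}(2) it is uniform for complex $x'$ near $x$. Hence
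\[
A^x(k)=x(k)+\int_0^\infty e^{\nu|k|^2s}B(\varphi^x_s,\varphi^x_s)(k)\,\ud s
\]
exists and is analytic in $x$. For $x=e_k+e_{-k}$ the nonlinearity vanishes along the orbit, and $A^x(k)=1$.

For $t=\ft_\e+\rho$, Duhamel's formula reads
\[
e^{\nu|k|^2t}X_t(k)=x(k)+\int_0^te^{\nu|k|^2s}B(X_s,X_s)(k)\,\ud s+\e e^{\nu|k|^2t}Z_t(k).
\]
The last term vanishes unless $n_*=1$. On $\Omega_\e$, the integral over a fixed interval $[0,s_2]$ converges uniformly to its deterministic counterpart, by Lemma~\ref{A1}(2). For the remaining part use \eqref{Bk}, the inequality $Z_s^*\le e^{\kappa(t-s)}Z^*_t$, and $\kappa n_*=\nu|k|^2/4$. Letting $\e\to0$ and then $s_2\to\infty$, we find
\[
\big|e^{\nu|k|^2t}X_t(k)-A^x(k)\big|\le o(1)+Ce^{\nu|k|^2t}(\e Z^*_t)^{n_*},
\]
with $C$ independent of $\rho$. Divide by $\e^{n_*}e^{\nu|k|^2t}=e^{\nu|k|^2\rho}$. The term $o(1)$ is absorbed because $Z^*_t\ge1$.
\end{proof}

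\begin{proof}[Proof of Proposition~\ref{P6}]
In case (1) take $a=\nu/(2\gamma)$, so that $\Lambda_a=\emptyset$. In case (2) take $a$ slightly larger than $\nu/\gamma$, so that $\Lambda_a=\cC$. Then $[\Pi_{\Lambda_a}Y^\e_{\rho}]$ is tight for each $\rho$, by Proposition~\ref{P5}. Proposition~\ref{P2} gives the tightness of $\sup_I[Y^\e]$.

It also gives a tight family $R_\e$ such that, for each fixed $T>0$, $[Y^\e_{-T}]\le R_\e e^{aT}$ with probability tending to one. Consequently, for all $k$ and $\delta>0$,
\begin{equation}\label{past}
\lim_{T\to\infty}\limsup_{\e\to0}\PP\big(|e^{-\nu|k|^2T}Y^\e_{-T}(k)-A(k)|>\delta\big)=0 .
\end{equation}
For $k\notin\Lambda_a$ this follows from $an(k)<\nu|k|^2$, and for $k\in\Lambda_a$ from Proposition~\ref{P5}. The process $\xi^A$ satisfies \eqref{past} as well.

We now argue by induction on $n(k)$. The noise cancels in the difference, so for $\rho\ge-T$,
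\[
(Y^\e_\rho-\xi^A_\rho)(k)=e^{-\nu|k|^2(\rho+T)}(Y^\e_{-T}-\xi^A_{-T})(k)+\int_{-T}^\rho e^{-\nu|k|^2(\rho-s)}\big(B^\e(Y^\e_s,Y^\e_s)-B^0(\xi^A_s,\xi^A_s)\big)(k)\,\ud s .
\]
For $R\ge1$ and $\e R\le1$ we have
\[
|(B^\e-B^0)(y,y)(k)|\le|k|\,\e R^{n(k)+1}\|y\|_R^2 .
\]
By tightness and \eqref{norms}, we may thus replace $B^\e$ by $B^0$. Since $B^0(y,y)(k)$ is a polynomial in finitely many modes of smaller depth, the integral tends to $0$ in probability, locally uniformly in $\rho$. Letting $T\to\infty$ in the first term and using \eqref{past} completes the induction.
\end{proof}

\appendix

\section{\textbf{Basic estimates for the dynamics}}\label{appA}

For $x\in H$ and a locally bounded Borel path $\zeta$ in $E$, consider $w=v+\zeta$, where $v$ is the continuous mild solution of \eqref{path} with $v_0=x$. The choice $\zeta=\e Z$ gives $X^{\e,x}$. By \eqref{bil},
\begin{equation}\label{heat}
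\|e^{t\nu\Delta}B(x,y)\|\le Ct^{-3/4}e^{-\nu t/2}\|x\|\|y\|,
\end{equation}
so there is a unique local solution.

\begin{lem}[The pathwise solution]\label{A1}
The solution is global and depends continuously on $x$. Moreover:
\begin{enumerate}
\item If $\zeta^*=\sup_{s\le t}\|\zeta_s\|$ is below a fixed constant, then $\|w_t\|\le e^{-\nu t/2}\|x\|+C\zeta^*$.
\item The map $(x',\zeta)\mapsto w$ extends to a bounded holomorphic map on a complex neighbourhood of $(x,0)$, where $\zeta$ and $w$ carry the supremum norm on $[0,\infty)$. In particular, $\sup_{s\le\ell^2}\|X^{\e,x}_s-\varphi^x_s\|\le C_x\e\ell^{6/\alpha}$ on $\Omega_\e$ for small $\e$.
\item If $x\ne0$, there are $c,C>0$ such that $\|\varphi^x_t\|\ge ce^{-Ct}$ for all $t\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
Incompressibility gives $|\langle B(w,w),v\rangle|\le C\|\zeta\|\|w\|\|v\|$. Hence
\[
\tfrac{\ud}{\ud t}\|v\|\le(-\nu+C\|\zeta\|)\|v\|+C\|\zeta\|^2 .
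\]
This proves global existence and (1). Continuity in $x$ follows from \eqref{heat}.

For (2), apply the holomorphic implicit function theorem to the mild equation, in the space of bounded continuous functions on $[0,\infty)$. The linearization at $\varphi^x$ is $I-\mathcal{T}$, where
\[
(\mathcal{T}u)_t=2\int_0^te^{(t-s)\nu\Delta}B(\varphi^x_s,u_s)\,\ud s .
\]
The orbit $\varphi^x$ is bounded and tends to $0$. By \eqref{heat}, the half-line splits into finitely many intervals on each of which $\mathcal{T}$ is a contraction. So $I-\mathcal{T}$ is invertible.

Statement (3) is the Dirichlet quotient argument of \cite{FS}. Put $\mathcal{E}_i=\||\nabla|^i\varphi^x_t\|^2$. The energy and enstrophy identities read $\dot{\mathcal{E}}_{-1}=-2\nu\mathcal{E}_0$ and $\dot{\mathcal{E}}_0=-2\nu\mathcal{E}_1$. Since $\mathcal{E}_0^2\le\mathcal{E}_{-1}\mathcal{E}_1$, the quotient $\mathcal{E}_0/\mathcal{E}_{-1}$ is nonincreasing. So $\mathcal{E}_{-1}\le\mathcal{E}_0$ decays at most exponentially.
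\end{proof}

The following argument is standard; compare \cite{DXZ}.

\begin{lem}[Invariant distributions]\label{A2}
For $\e\le1$ there is an invariant distribution. Every invariant distribution $\mu$ satisfies $\int\|x\|^{\alpha/2}\mu(\ud x)\le C$, with $C$ independent of $\e$.
\end{lem}

\begin{proof}
Let $p=\alpha/2$ and $V(x)=(1+\|x\|^2)^{p/2}$. The first two derivatives of $V$ are bounded, and $|V(x+z)-V(x)|\le\|z\|^p$. So the noise contributes a bounded term to It\^o's formula. Since $\langle B(x,x),x\rangle=0$, the drift of $V(X_t)$ is at most $C-\nu p\,V_1(X_t)$, where
\[
V_1(x)=\|\nabla x\|^2(1+\|x\|^2)^{p/2-1}\ge V(x)-1 .
\]
Thus $\EE V(X^{\e,x}_t)\le e^{-\nu pt}V(x)+C$. The moment bound follows by integrating a truncation of this inequality and letting $t\to\infty$. The time averages of $\EE V_1(X_t)$ are bounded, and the sublevel sets of $V_1$ are relatively compact in $H$. Existence follows from the Krylov--Bogoliubov theorem.
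\end{proof}

\begin{lem}[Short times, uniformly in $\eta$]\label{A3}
For each $R$ there are $T_0,C>0$ with the following property. Let $\eta\in[0,1]$ and $\|y\|\le R$. Replace $\theta L$ in \eqref{resc} by a path $f$ with $f_0=0$ and $\sup\|f\|\le1$. Then there is a unique bounded mild solution in $H$ on $[0,T_0]$, and it is smooth in $(y,f)$. For $0\le\varsigma\le s\le t\le T_0$, the solution and its Jacobian satisfy
\begin{gather}
\|Y_t-e^{t\nu\Delta}y-f_t\|\le Ct^{1/4},\qquad\|J_{s,t}-e^{(t-s)\nu\Delta}\|\le C(t-s)^{1/4},\label{short1}\\
\|e^{\varsigma|\nabla|}Y_s\|\le C,\qquad\|e^{\varsigma|\nabla|}J_{s,t}u\|\le C\|e^{\varsigma|\nabla|}u\|.\label{short2}
\end{gather}
\end{lem}

\begin{proof}
The function $v=Y-f$ solves
\[
v_t=e^{t\nu\Delta}y+\int_0^te^{(t-s)\nu\Delta}\big(\nu\Delta f_s+B^\eta(v_s+f_s,v_s+f_s)\big)\ud s .
\]
By \eqref{heat}, which holds for $B^\eta$, the integral has size and Lipschitz constant $O(t^{1/4})$ on bounded sets. The contraction principle gives existence, uniqueness, smoothness and \eqref{short1}.

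As in \cite{FT}, the same estimate holds in the norm $\sup_t\|e^{t|\nabla|}v_t\|$. Indeed, $e^{s|j+l|}\le e^{s|j|}e^{s|l|}$, and $e^{t|k|-\nu t|k|^2}\le Ce^{-\nu t|k|^2/2}$ for $t\le1$. This gives the first bound in \eqref{short2}. The second follows from the linearized equation with the fixed weight $e^{\varsigma|\nabla|}$.
\end{proof}

This local solution agrees with the process defining $P^{\eta,\theta}$. For $\eta>0$ this follows from uniqueness for \eqref{NS}, and for $\eta=0$ from triangularity.

\section{\textbf{A three-balls inequality on path space}}\label{appB}

Let $\mathcal{H}$ be the complexification of $L^2(0,1;E)$. A smooth or step path is atypical for the noise. Nevertheless, a bounded holomorphic function which is not small at such a path cannot be small at almost all paths of the noise.

\begin{lem}[Propagation of smallness]\label{lem:three}
There are $R_0,\vartheta,c_0>0$, depending only on the law of $L$, with the following property. Let $\Gamma$ be a holomorphic map from $\{\|g\|_{\mathcal H}<R_0\}$ into the closed unit ball of a complex Banach space. For every $g:[0,1]\to E$ with $g_0=0$ and total variation at most $1$,
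\[
\PP\Big(\|L\|_{\mathcal H}<R_0\ \text{ and }\ \|\Gamma(L)\|\ge\|\Gamma(g)\|^{1/\vartheta}\Big)\ge c_0 .
\]
\end{lem}

\begin{proof}
\textbf{Step 1: Dyadic decomposition.} Let $\mathcal{D}_i$ be the set of dyadic intervals of length $2^{-i}$ in $[0,1]$, and put $a_0=2+2/\alpha$. For $I\in\mathcal{D}_i$, the increment $S(I)$ has the law of $2^{-2i/\alpha}S_1$, and $\EE S_1^{-1}<\infty$. By Markov's inequality, for large $C_1$ the event
\[
S_1\le C_1,\qquad S(I)\ge C_1^{-1}2^{-a_0i}\quad\text{for all }i\ge0,\ I\in\mathcal{D}_i
\]
has probability at least $\frac12$. We condition on a path $S$ in this event.

For a path $h$, let $\mathcal{I}_ih$ agree with $h$ at the endpoints of the intervals of $\mathcal{D}_i$ and be affine in $S_t$ between them. Put $h^{(i)}=\mathcal{I}_ih-\mathcal{I}_{i-1}h$, with $\mathcal{I}_{-1}=0$. For a path $h$ in the range of $\mathcal{I}_i$, the Cameron--Martin norm is
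\[
|h|_S^2=\sum_{I\in\mathcal{D}_i}\frac{\|\Sigma^{-1/2}h(I)\|^2}{S(I)} .
\]
By L\'evy's construction of Brownian motion, the $L^{(i)}$ are independent standard Gaussian vectors for this norm. They take values in mutually orthogonal spaces of dimension at most $2^i\dim E$, which also contain the $g^{(i)}$.

On $I\in\mathcal{D}_i$, the variance of $L-\mathcal{I}_iL$ is at most $CS(I)$, and $\|g-\mathcal{I}_ig\|$ is at most the variation of $g$ on $\bar I$. Hence $L=\sum L^{(i)}$ and $g=\sum g^{(i)}$ in $\mathcal{H}$, and
\begin{equation}\label{dy}
\EE\|L^{(i)}\|_{\mathcal H}^2+\|g^{(i)}\|_{\mathcal H}^2\le C2^{-i},\qquad|g^{(i)}|_S^2\le|\mathcal{I}_ig|_S^2\le C2^{a_0i}.
\end{equation}

\textbf{Step 2: An analytic family.} For $\operatorname{Re}z>-\frac14$ define
\[
L^z=\sum_{i\ge0}\Big((1-b_i)L^{(i)}+b_i\,g^{(i)}\Big),\qquad b_i=2^{-(i+1)z}.
\]
By \eqref{dy}, the family is almost surely holomorphic, and $\EE\sup_z\|L^z\|_{\mathcal H}\le C$. Choose $R_0>1$ such that $\sup_z\|L^z\|_{\mathcal H}<R_0$ with probability at least $\frac12$. Note that $L^0=g$.

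For real $z\ge a_0$ we have $b_i\le\frac18$. The density of $\mathcal{N}(m,s^2)$ with respect to $\mathcal{N}(0,1)$ has second moment
\[
\big(s^2(2-s^2)\big)^{-1/2}\exp\big(m^2/(2-s^2)\big).
\]
Take $s=1-b_i$ and multiply over all coordinates. It follows that $\cL(L^z)$ has a density with respect to $\cL(L)$, with second moment at most
\[
\exp\Big(C\sum_ib_i^2(2^i+2^{a_0i})\Big)\le C .
\]
By the Cauchy--Schwarz inequality, for every Borel set $U$,
\begin{equation}\label{cs}
\PP(L^z\in U)\le C\,\PP(L\in U)^{1/2}.
\end{equation}

\textbf{Step 3: Harmonic measure.} Let $\mathbb{D}$ be the open disc with diameter $(-\frac14,a_0+2)$, and let $J=[a_0,a_0+1]$. Let $\omega$ be the harmonic measure of $\mathbb{D}\setminus J$ at $0$, restricted to $J$, and put $\vartheta=\omega(J)/2>0$. Let
\[
U=\{h:\|h\|_{\mathcal H}<R_0,\ \|\Gamma(h)\|\ge\|\Gamma(g)\|^{1/\vartheta}\}.
\]
On the event $\sup_z\|L^z\|_{\mathcal H}<R_0$, the function $z\mapsto\ln\|\Gamma(L^z)\|$ is subharmonic and nonpositive on $\mathbb{D}$. Therefore
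\[
\ln\|\Gamma(g)\|\le\int_J\ln\|\Gamma(L^z)\|\,\omega(\ud z).
\]
This forces $\omega\{z\in J:L^z\notin U\}\le\vartheta$, which is trivially true if $\Gamma(g)=0$. Taking expectations, we get $\int_J\PP(L^z\in U)\,\omega(\ud z)\ge\vartheta/2$. So $\PP(L^z\in U)\ge\frac14$ for some $z\in J$. By \eqref{cs}, $\PP(L\in U)\ge c$. The constant is uniform over the paths $S$ of Step 1, and averaging over $S$ completes the proof.
\end{proof}

\end{document}
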